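\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathfrak c}
\newcommand{\N}{\mathbb N}
\newcommand{\res}{\mathord{\restriction}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cf}{cf}

\begin{document}

\title[Indecomposable spaces of every density]{Every infinite cardinal is the density of an indecomposable Banach space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that there are indecomposable Banach spaces of all infinite densities. When $\kappa>\omega_1$ is regular and $\kappa^\omega=\kappa$, the space of density $\kappa$ is of the form $C(K)$, where $K$ is connected and each operator is a weakly compact perturbation of a multiplication. This removes the generalized continuum hypothesis from a theorem of Koszmider, Shelah and \'Swi\c etek. The other densities above the continuum, some of which are impossible for indecomposable spaces $C(K)$, are reached by gluing such spaces inside a sum of Tsirelson type.
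\end{abstract}

\maketitle

\section{Introduction}

An infinite dimensional Banach space is \emph{indecomposable} if each bounded projection on it has finite rank or finite corank. This paper concerns three questions about the size of such spaces. The first is due to Argyros (see \cite{KSS}) and the second to Johnson and Lindenstrauss \cite{JL}.

\begin{enumerate}
\item[(A)] \emph{Are the densities of indecomposable Banach spaces bounded?}
\item[(B)] \emph{Must an infinite dimensional Banach space have an infinite dimensional complemented subspace of density at most the continuum $\cc$?}
\item[(C)] \emph{Which cardinals are densities of indecomposable Banach spaces?}
\end{enumerate}

The first indecomposable space, due to Gowers and Maurey \cite{GM}, is hereditarily indecomposable. Argyros and Tolias \cite{AT} found a hereditarily indecomposable space of density $\cc$, and none can be larger \cite{AT,PY}. Examples of another kind were discovered by Koszmider \cite{few}.

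\begin{definition}
Let $K$ be compact and Hausdorff. The space $C(K)$ has \emph{few operators} if every operator on it is the sum of the multiplication by some $g\in C(K)$ and a weakly compact operator.
\end{definition}

If $K$ is infinite and connected and $C(K)$ has few operators, then $C(K)$ is indecomposable \cite{few}. Such a space of density $\cc$ exists in ZFC \cite{Pl}. Larger spaces with few operators were obtained by forcing in \cite{big,large}. Then Koszmider, Shelah and \'Swi\c etek \cite{KSS} answered (A) and (B) negatively under the generalized continuum hypothesis (GCH). Their spaces have few operators, and their densities are the successors of cardinals of uncountable cofinality. They asked whether GCH can be removed. Later work of Koszmider and Silber \cite{KS} treats subspaces of indecomposable spaces of density at most $\cc$. We know of no earlier ZFC example of an indecomposable space of density above $\cc$.

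We settle all three questions in ZFC.

\begin{theorem}\label{main}
For every infinite cardinal $\kappa$ there is an indecomposable Banach space of density $\kappa$. If $\kappa>\omega_1$ is regular and $\kappa^\omega=\kappa$, it can be chosen of the form $C(K)$ with few operators, where $K$ is compact, Hausdorff and connected.
\end{theorem}

\begin{proof}
The second assertion is Theorem \ref{regular}. For $\kappa\le\cc$ take a closed subspace of density $\kappa$ of the space from \cite{AT}. Let $\kappa>\cc$, and let $\lambda\le\kappa$ be the least cardinal with $\lambda^\omega\ge\kappa$. Then $\lambda>\cc$ and $\mu^\omega<\lambda$ for all $\mu<\lambda$. If $\lambda$ is regular, then $\lambda^\omega=\lambda=\kappa$ and Theorem \ref{regular} applies. If $\lambda$ is singular, use Theorem \ref{singular}.
\end{proof}

The second assertion covers $\kappa=(\mu^\omega)^+$ for every infinite $\mu$, and under GCH it covers all the densities obtained in \cite{KSS}. The first assertion cannot be witnessed by spaces $C(K)$ alone. Indeed, if the density of $C(K)$ has countable cofinality, then some increasing sequence of proper closed unital subalgebras has dense union. Choose $x_n\ne y_n$ not separated by the $n$-th of them. The measures $\delta_{x_n}-\delta_{y_n}$ are weak$^*$ null but not weakly null, so $C(K)$ has a complemented copy of $c_0$ \cite{Sch}.

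As in \cite{KSS}, we build $C(K)$ by adding sums of disjoint functions, cut down by coordinates which run along a ladder. There the principle $\diamondsuit$ predicts how an operator acts on these coordinates. We avoid prediction by giving up the countable chain condition. Each disjoint sequence receives its own coordinates, and those used for its $n$-th term have sum at most $n$. Because this bound is finite, at any given point an operator notices only countably many of them. Because it tends to infinity, any finitely many of the new sums can be switched off together. Rigidity then comes from disjoint stationary sets, a device which goes back to Shelah's work on abelian groups \cite{Sh}. Sections 2 and 3 carry this out and prove:

\medskip
\noindent\textbf{Theorem \ref{regular}.} \emph{If $\kappa>\omega_1$ is regular and $\kappa^\omega=\kappa$, then there is a connected compact Hausdorff $K$ such that $C(K)$ has density $\kappa$, has few operators and is indecomposable.}
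\medskip

In Section 4 we put a norm on a sum of such spaces. It is defined by a norming set in the manner of Tsirelson \cite{Ts}, and it is used, as in \cite{GM}, to produce conflicting upper and lower estimates. The smallness condition in its definition is akin to the constraints of \cite{AM}, and vectors indexed by the branches of a tree raise the density, as in \cite{JL,AT}. In Section 5 we glue the summands together and obtain:

\medskip
\noindent\textbf{Theorem \ref{singular}.} \emph{Let $\lambda>\cc$ be singular, with $\mu^\omega<\lambda$ for all $\mu<\lambda$. If $\lambda\le\kappa\le\lambda^\omega$, then there is an indecomposable Banach space of density $\kappa$.}
\medskip

Scalars are real, operators are bounded, and $\N=\{1,2,\dots\}$. In set theory we follow \cite{Jech}. Functions are \emph{disjoint} if their product is zero. A sequence $(z_k)$ is \emph{wuC} if the norms of all finite sums $\sum\pm z_k$ are bounded. An operator \emph{kills} a sequence if it maps it to a norm null sequence. We use the injectivity of $\ell_\infty(\Gamma)$ and of $L_\infty(m)$, and the following classical results (see \cite{AK,DU} for the first three and \cite{PS} for the last).
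\begin{itemize}
\item (Grothendieck, Pe\l czy\'nski) For an operator defined on $C(K)$ these are equivalent: it is weakly compact; it is strictly singular; it kills wuC sequences; it kills weakly null sequences.
\item (Dieudonn\'e, Grothendieck) A bounded set of Radon measures $\nu$ on $K$ is relatively weakly compact if and only if $\sup_\nu|\nu|(U_l)\to0$ for all sequences of pairwise disjoint open sets $U_l$. Such a set is uniformly absolutely continuous with respect to some finite positive measure.
\item (Rosenthal) If $a_{kj}\ge0$, $\sup_k\sum_ja_{kj}<\infty$ and $\eps>0$, then there is an infinite $N\subseteq\N$ with $\sum_{j\in N\setminus\{k\}}a_{kj}<\eps$ for all $k\in N$.
\item (Pe\l czy\'nski, Semadeni) If $K$ is scattered, then every infinite dimensional closed subspace of $C(K)$ contains a copy of $c_0$.
\end{itemize}

\section{Ladder systems and connectedness}

For each ordinal $\delta$ of cofinality $\omega$ fix a strictly increasing cofinal map $\eta_\delta:\N\to\delta$. For an ordinal $\tau$ let
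\[
\Omega_\tau=\Big\{x\in[0,1]^{\tau\times\N\times\tau}:\ \sum_{\xi<\tau}x(i,n,\xi)\le n\ \text{ for all }i<\tau,\ n\in\N\Big\}.
\]
This is a compact convex set, closed under decreasing coordinates. Put $d_{i,n,\xi}(x)=x(i,n,\xi)$. We call $\{i\}\times\N\times\tau$ the \emph{column} $i$, and $\{i\}\times\{n\}\times\tau$ the \emph{cell} $(i,n)$. If $\sigma<\tau$, restriction maps $\Omega_\tau$ onto $\Omega_\sigma$, so we regard $\ell_\infty(\Omega_\sigma)$ as a subalgebra of $\ell_\infty(\Omega_\tau)$.

\begin{definition}
A \emph{system} of length $\tau$ is a sequence $(S_i,(f^i_n)_{n\in\N})_{i<\tau}$ with the following properties. The $S_i$ are pairwise disjoint subsets of $\{\delta<\tau:\cf\delta=\omega\}$. For each $i$, the $f^i_n$ are pairwise disjoint $[0,1]$-valued elements of $A(i)$. Here, for $J\subseteq\tau$, $A(J)$ is the closed unital subalgebra of $\ell_\infty(\Omega_\tau)$ generated by all $d_{j,n,\xi}$ with $j\in J$ and by the pointwise sums
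\[
g_{j,\delta}=\sum_{n\in\N}f^j_n\,(1-d_{j,n,\eta_\delta(n)})\qquad(j\in J,\ \delta\in S_j).
\]
The \emph{algebra of the system} is $A=A(\tau)$. The column $i$ is \emph{free} if $f^i_n=0$ for all $n$. The system is \emph{full} if $\tau$ is a regular uncountable cardinal and every pairwise disjoint sequence of $[0,1]$-valued elements of $A$ equals $(f^i_n)_n$ for $\tau$ many $i$ such that $S_i$ is stationary in $\tau$.
\end{definition}

In particular, a full system has $\tau$ free columns. We write $\Omega$ for $\Omega_\tau$ when $\tau$ is understood. By induction on $i$, each element of $A$ is a Baire function which depends on countably many coordinates. We write $A=C(K)$ and identify $\Omega$ with a dense subset of $K$; this identification need not be continuous.

Call $J\subseteq\tau$ \emph{closed} if $f^i_n\in A(J\cap i)$ for all $i\in J$ and $n\in\N$. Ordinals are closed, unions of closed sets are closed, and every countable set lies in a countable closed set. If $J$ is closed, the elements of $A(J)$ depend only on the columns in $J$.

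\begin{lemma}\label{exist}
Let $\kappa=\kappa^\omega$ be regular. Every system of length $\sigma<\kappa$ extends to a full system of length $\kappa$. The algebra of the latter has density $\kappa$.
\end{lemma}

\begin{proof}
Choose pairwise disjoint stationary sets $S_i\subseteq\{\delta\in\kappa\setminus\sigma:\cf\delta=\omega\}$ for $\sigma\le i<\kappa$. Each $A(i)$ will have at most $\kappa^\omega=\kappa$ elements, and each sequence in $A$ will lie in some $A(i)$ with $i<\kappa$. So the usual bookkeeping lets us choose the $f^i_n$ recursively in such a way that every relevant sequence is listed $\kappa$ times. The coordinate functions are at distance $1$ from each other.
\end{proof}

The next lemma removes unwanted generators at the cost of a small change of the point of evaluation. It holds for every system.

\begin{lemma}\label{elim}
Let $J$ be closed, $h\in A$, $z\in\Omega$ and $\eps>0$. There are $h'\in A(J)$ with $|h'(z)-h(z)|<\eps$, a finite set $L$ of columns outside $J$, and a finite set $F$ of pairs $(i,\delta)$ with $\delta\in S_i$, such that the following holds. For each $x\in\Omega$ which agrees with $z$ on the columns in $L$ there is $y\in\Omega$ such that
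\begin{enumerate}[(a)]
\item $|h(y)-h'(x)|<\eps$;
\item $y$ differs from $x$ in finitely many cells. For each such cell $(i,n)$ we have $i\notin J$ and $f^i_n(y)>0$, and on this cell $y$ is the characteristic function of a subset of $\{(i,n,\eta_\delta(n)):(i,\delta)\in F\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove this for $h\in A(J\cup\alpha)$ by induction on $\alpha$, changing only columns below $\alpha$. For $\alpha=0$ take $h'=h$ and $y=x$. Limit steps follow by approximation. Let $\alpha=i+1$ with $i\notin J$. By approximation we may assume that $h$ is a polynomial in elements of $A(J\cup i)$, in finitely many $d_{i,n,\xi}$, and in $g_{i,\delta}$ for $\delta$ from a finite set $D$. Choose $n_0\ge|D|$ such that these $d_{i,n,\xi}$ have $n\le n_0$, and $f^i_n(z)=0$ for $n>n_0$. In the polynomial, replace $d_{i,n,\xi}$ by the constant $z(i,n,\xi)$ and $g_{i,\delta}$ by
\[
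\sum_{n\le n_0}f^i_n\,\big(1-z(i,n,\eta_\delta(n))\big).
\]
We get $h^-\in A(J\cup i)$ with $h^-(z)=h(z)$. Apply the inductive hypothesis to $h^-$, then add $i$ to $L$ and $\{i\}\times D$ to $F$.

Given $x$, let $y^-$ be the point provided for $h^-$. It agrees with $z$ on the column $i$. If $f^i_n(y^-)=0$ for all $n>n_0$, put $y=y^-$. Otherwise there is exactly one $n>n_0$ with $f^i_n(y^-)>0$. Then obtain $y$ by filling the cell $(i,n)$ with the characteristic function of $\{(i,n,\eta_\delta(n)):\delta\in D\}$. This is allowed because $|D|\le n$. Elements of $A(J\cup i)$ do not depend on the column $i$. Hence (b) holds, and $h(y)=h^-(y^-)$ in both cases.
\end{proof}

\begin{corollary}\label{subst}
\begin{enumerate}[(a)]
\item Let $u\in\ell_\infty(\Omega)$ depend only on the columns in a closed set $J$. Let $d$ be the constant $1$ or a coordinate function from a free column outside $J$. If $ud\in A$, then $u\in A(J)$.
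\item Let $h\in A$, $z\in\Omega$ and $\eps>0$. There is a finite set $L$ of columns such that, whenever $x$ agrees with $z$ on $L$, some $y\in\Omega$ agrees with $x$ on all free columns and satisfies $|h(y)-h(z)|<\eps$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a) apply Lemma \ref{elim} to $h=ud$ and a point $z$ with $d(z)=1$. If $x$ agrees with $z$ outside $J$, then $h(y)=u(x)$, so $|u(x)-h'(x)|<\eps$. Both $u$ and $h'$ depend only on $J$, so $\|u-h'\|\le\eps$. For (b) apply the lemma with $J=\emptyset$ and $\eps/2$; then $h'$ is a constant.
\end{proof}

\begin{lemma}\label{connected}
The only idempotents of $A$ are $0$ and $1$. Thus $K$ is connected.
\end{lemma}

\begin{proof}
Let $e$ be an idempotent and let $\alpha$ be least with $e\in A(\alpha)$. If $\alpha$ were a limit ordinal, $e$ would be within $1/3$ of an element of some $A(\beta)$ with $\beta<\alpha$. It would then be a continuous function of that element, and so belong to $A(\beta)$. Suppose that $\alpha=i+1$. On a segment whose endpoints differ only in the column $i$, all generators of $A(i+1)$ are affine. So $e$ is continuous, and hence constant, on each such segment. Thus $e$ does not depend on the column $i$, and $e\in A(i)$ by Corollary \ref{subst}(a). Therefore $\alpha=0$.
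\end{proof}

\section{Few operators from stationary sets}

In this section $A=C(K)$ is the algebra of a full system of length $\kappa>\omega_1$. With Section 5 in mind, we allow operators whose values are only close to $A$.

\begin{definition}
An operator $T:A\to\ell_\infty(\Omega)$ is \emph{tame} if there is a finite positive Baire measure $m$ on $\Omega$ with $\dist(Tv,A)\le\|v\|_{L_2(m)}$ for all $v\in A$.
\end{definition}

Every operator from $A$ to $A$ is tame. We first verify the weak multiplier condition of \cite{few}. The first step of the proof is an extraction of Rosenthal's type, which plays the role of \cite[Lemma 2.1]{KSS}.

\begin{proposition}\label{multiplier}
Let $T$ be tame, let $f_l\in A$ be pairwise disjoint and $[0,1]$-valued, and let $x_l\in\Omega$ satisfy $f_l(x_l)=0$. Then $Tf_l(x_l)\to0$.
\end{proposition}

\begin{proof}
Suppose that $|Tf_l(x_l)|>c>0$ for all $l$ in an infinite set $N$, and put $\eps=c/30$. For each $l$ there is at most one $k$ with $f_k(x_l)>0$, and $k\neq l$. By Ramsey's theorem we may shrink $N$ so that $f_k(x_l)=0$ for all $k,l\in N$. We may also assume that $\bigcup_{k\in N}\{f_k>0\}$ has $m$-measure less than $\eps^2$.

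For $M\subseteq N$ let $V(M)$ be the set of $v\in A$ with $|v|\le1$ which vanish outside $\bigcup_{k\in M}\{f_k>0\}$. If $v\in V(N)$, then $\dist(Tv,A)<\eps$. So there is a countable set $\Delta(v)$ of coordinates such that
\begin{equation}\label{local}
|Tv(x)-Tv(y)|\le2\eps\quad\text{whenever $x$ and $y$ agree on $\Delta(v)$.}
\end{equation}

\emph{Step 1.} We find an infinite $N'\subseteq N$, points $x'_l$ and a countable set $\Delta$ of coordinates such that, if $l\in N'$ and $y$ agrees with $x'_l$ on $\Delta$, then
\begin{enumerate}[(i)]
\item $f_k(y)=0$ for all $k\in N$;
\item $|Tf_l(y)-Tf_l(x_l)|\le2\eps$;
\item $|Tv(y)|\le3\eps$ for all $v\in V(N'\setminus\{l\})$.
\end{enumerate}
Let $\Delta_0$ be a countable set which contains all $\Delta(f_l)$, $l\in N$, and on which all $f_l$ depend. Then (i) and (ii) hold whenever $y$ agrees with $x_l$ on $\Delta_0$. We recursively construct infinite sets $N_j\subseteq N$, countable sets $\Delta_j\supseteq\Delta_0$ and, for $l\in N_j$, points $x^j_l$ agreeing with $x_l$ on $\Delta_0$ and functions $w^j_l\in V(N\setminus N_j)$, so that
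\[
Tw^j_l(x^j_l)\ge j\eps,\qquad\Delta(w^j_l)\subseteq\Delta_j.
\]
Start with $N_0=N$, $x^0_l=x_l$, $w^0_l=0$ and $\Delta(0)=\emptyset$. At stage $j$ split $N_j$ into infinite sets $M_1,M_2,\dots$. If (iii) holds for some $N'=M_s$ with the points $x^j_l$ and the set $\Delta_j$, we are done. Otherwise choose for each $s$ an index $l=l_s\in M_s$, a point $x^{j+1}_l$ agreeing with $x^j_l$ on $\Delta_j$, and $v\in V(M_s\setminus\{l\})$ with $Tv(x^{j+1}_l)>3\eps$. Put $N_{j+1}=\{l_s:s\in\N\}$ and $w^{j+1}_l=w^j_l+v$, and enlarge $\Delta_j$ accordingly. Then $w^{j+1}_l\in V(N\setminus N_{j+1})$, and $Tw^{j+1}_l(x^{j+1}_l)\ge(j+1)\eps$ by \eqref{local}. As $j\eps\le\|T\|$, the process stops. We may assume that each $x'_l$ vanishes outside $\Delta$.

\emph{Step 2.} Let $J$ be a countable closed set containing all columns which meet $\Delta$. We claim that the sequences $(a(x'_l))_{l\in N'}$ with $a\in A(J)$ form a separable subset of $\ell_\infty(N')$. It is enough to see that the generators give countably many sequences. This is clear for the coordinate functions. The sequence given by $g_{j,\delta}$ is determined by $j$ and the set $\Delta\cap\{(j,n,\eta_\delta(n)):n\in\N\}$. This set is finite unless $\delta$ lies in the closure of the set of third coordinates of elements of $\Delta$, and that closure is countable. The claim follows.

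For $M\subseteq N'$ let $t_M(l)=Tf_l(x_l)$ if $l\in M$, and $t_M(l)=0$ if $l\in N'\setminus M$. If $M\triangle M'$ is infinite, then $\limsup_l|t_M(l)-t_{M'}(l)|\ge c$. Considering an uncountable almost disjoint family, we find $M\subseteq N'$ such that
\begin{equation}\label{omit}
\limsup_{l\in N'}|a(x'_l)-t_M(l)|\ge c/3\qquad\text{for all }a\in A(J).
\end{equation}

\emph{Step 3.} Choose $i\notin J$ such that $S_i$ is stationary, $f^i_n=f_n$ for $n\in M$, and $f^i_n=0$ for $n\notin M$. For $l\in M$ put $v_{l,\xi}=f_l\,d_{i,l,\xi}\in V(N)$. Since $\sum_\xi v_{l,\xi}\le l$, we have
\[
\sum_{\xi<\kappa}|Tv_{l,\xi}(y)|\le l\,\|T\|\qquad(y\in\Omega).
\]
For $\beta<\kappa$ let $\Xi_\beta$ consist of the points of $\Omega$ of the form $x'_l+1_Z$, where $Z\subseteq\beta\times\N\times\beta$ is finite. Then $|\Xi_\beta|<\kappa$. So there is $\beta^*<\kappa$ such that $Tv_{l,\xi}$ vanishes on $\Xi_\beta$ for all $l\in M$ and $\xi\ge\beta^*$. By stationarity there is $\delta\in S_i$ such that $\beta^*<\delta$ for all $\beta<\delta$, and $\delta\times\N\times\delta$ contains $\Delta$ and all $\Delta(v_{l,\xi})$ with $\xi<\delta$.

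Let $g=g_{i,\delta}\in V(M)$, and choose $h\in A$ with $\|h-Tg\|<\eps$. Apply Lemma \ref{elim} to $J$, $h$ and $z=0$, obtaining $h'\in A(J)$ and $F$. The points $x'_l$ vanish outside the columns in $J$. So we get points $y_l=x'_l+1_{Z_l}$ with
\begin{equation}\label{approx}
|Tg(y_l)-h'(x'_l)|<2\eps,
\end{equation}
where $Z_l$ is a finite set of triples $(j,n,\eta_{\delta'}(n))$ with $(j,\delta')\in F$, $j\notin J$ and $f^j_n(y_l)>0$. In particular $y_l$ agrees with $x'_l$ on $\Delta$. By (i), no such triple has $j=i$. The sets $S_j$ are disjoint, so none has $\delta'=\delta$. For $\delta'\ne\delta$, the values of $\eta_{\delta'}$ below $\delta$ are bounded in $\delta$. As $F$ is finite, there is a single $\beta<\delta$ such that
\[
Z_l\cap(\delta\times\N\times\delta)\subseteq\beta\times\N\times\beta\qquad\text{for all }l\in N'.
\]
Thus $y_l$ agrees on $\delta\times\N\times\delta$ with a point of $\Xi_\beta$. For large $l\in M$ we have $\eta_\delta(l)\ge\beta^*$, and then $|Tv_{l,\eta_\delta(l)}(y_l)|\le2\eps$ by \eqref{local}.

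For $l\in M$ the function $g-f_l+v_{l,\eta_\delta(l)}$ belongs to $V(N'\setminus\{l\})$. For $l\in N'\setminus M$ so does $g$. Hence (ii) and (iii) give $|Tg(y_l)-t_M(l)|\le7\eps$ for all large $l\in N'$. By \eqref{approx}, $\limsup_l|h'(x'_l)-t_M(l)|\le9\eps<c/3$. This contradicts \eqref{omit}.
\end{proof}

\begin{proposition}\label{few}
If $T$ is tame, then there is $g\in A$ such that $v\mapsto Tv-gv$ is weakly compact.
\end{proposition}

\begin{proof}
For $x\in\Omega$ write the measure on $K$ which represents $v\mapsto Tv(x)$ as $u(x)\delta_x+\nu_x$, where $\nu_x(\{x\})=0$. The set of all $\nu_x$ is relatively weakly compact. Otherwise there would be $c>0$, disjoint open sets $U_l\subseteq K$ and points $x_l$ with $|\nu_{x_l}|(U_l)>c$. We could then find $[0,1]$-valued $f_l\in A$ supported in $U_l\setminus\{x_l\}$ with $|Tf_l(x_l)|=|\int f_l\,d\nu_{x_l}|>c/3$, contrary to Proposition \ref{multiplier}. So the $\nu_x$ are uniformly absolutely continuous with respect to a finite positive measure $\nu$.

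Let $i$ be a free column. Since $\sum_\xi d_{i,1,\xi}\le1$, some $d_i=d_{i,1,\xi(i)}$ satisfies $\int d_i\,d\nu=\int d_i\,dm=0$. Then $Td_i\in A$ and $Td_i=ud_i$. Thus the restriction of $u$ to $\{d_i>0\}$ depends only on a countable set $C_i\ni i$ of columns. For some free column $i_0$ the set
\[
I=\{i: i\text{ is free and }i_0\notin C_i\}
\]
is uncountable. Indeed, if this failed for $\omega_1$ choices of $i_0$, then some $C_i$ would contain all of them, because there are more than $\omega_1$ free columns.

Let $x^i$ be the point obtained from $x$ by filling the column $i$ with the characteristic function of $\{(i,1,\xi(i))\}$. Put $g(x)=u(x^{i_0})$. Then $g$ depends only on the columns in $C_{i_0}$, and $g=u$ on $\Omega'=\bigcup_{i\in I}\{d_i>0\}$. Take a countable closed $J\supseteq C_{i_0}$ and $i\in I\setminus J$. Since $gd_i=Td_i\in A$, Corollary \ref{subst}(a) gives $g\in A$.

Each $a\in A$ satisfies $a(x)=a(x^i)$ for all but countably many $i\in I$. So $\Omega'$ is norming for $A$. Let $(v_k)$ be wuC in $A$. It is bounded and pointwise null on $K$. Hence $Tv_k(x)-g(x)v_k(x)=\int v_k\,d\nu_x$ tends to $0$ uniformly on $\Omega'$, and $\dist(Tv_k-gv_k,A)\le\|v_k\|_{L_2(m)}\to0$. It follows that $\|Tv_k-gv_k\|\to0$.
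\end{proof}

We will use several times the following observation. If $u\in A$ does not depend on the column $i$, then
\begin{equation}\label{test}
(d_{i,1,k})_{k\in\N}\text{ is wuC and }\|u\,d_{i,1,k}\|=\|u\|\text{ for all }k.
\end{equation}

\begin{theorem}\label{regular}
If $\kappa>\omega_1$ is regular and $\kappa^\omega=\kappa$, then there is a connected compact Hausdorff $K$ such that $C(K)$ has density $\kappa$, has few operators and is indecomposable.
\end{theorem}

\begin{proof}
Take the algebra of a full system of length $\kappa$ and use Lemmas \ref{exist} and \ref{connected} and Proposition \ref{few}. If a projection $P$ is a weakly compact perturbation of the multiplication by $g$, then the multiplication by $g^2-g$ is weakly compact. So $g^2=g$ by \eqref{test}, and $g$ is $0$ or $1$. Thus $P$ or $I-P$ is a strictly singular projection, and so has finite rank.
\end{proof}

\section{Controlling sequences which spread over levels}

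From now on $\lambda>\cc$ is singular, $\mu^\omega<\lambda$ for all $\mu<\lambda$, and $\lambda\le\kappa\le\lambda^\omega$. Put $\theta=\cf\lambda$. If $\theta>\omega$, then $\kappa=\lambda$. The ordinals $p<\theta$ will be called \emph{levels}.

Choose regular cardinals $\lambda_p=\lambda_p^\omega$ for $p<\theta$, cofinal in $\lambda$, with $\lambda_0>\theta^\omega$ and $\lambda_p>\sup_{q<p}\lambda_q$. Cardinals of the form $(\mu^\omega)^+$ will do. By Lemma \ref{exist} there is a chain of full systems of lengths $\lambda_p$, each extending the earlier ones. Let $Y_p$ be their algebras. The union of the chain is a system of length $\lambda$. Its algebra contains the increasing chain $(Y_p)$, and we write $\Omega=\Omega_\lambda$. Below we reserve various free columns for special purposes. They are all distinct and smaller than $\lambda_0$.

A \emph{vector} is an element $z=(z(p))_{p<\theta}$ of $\prod_pY_p$. For $E\subseteq\theta$ the vector $z\res E$ agrees with $z$ on $E$ and is zero elsewhere. We identify $Y_p$ with the space of vectors supported on the level $p$. An \emph{interval} is a set $[p,p']$ with $p\le p'<\theta$, and $E<E'$ means $\max E<\min E'$. A \emph{block sequence} is a sequence of finitely supported vectors with supports in successive intervals.

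\subsection{The norm}

A \emph{schedule} is a sequence $\gamma=(I^\gamma_t)_{t\in\N}$ of successive intervals. Put $\min\gamma=\min I^\gamma_1$. For each of the $\theta^\omega$ schedules reserve a free column $i(\gamma)$, and let $d_{\gamma,t}=d_{i(\gamma),16,t}\in Y_0$. Thus $\sum_td_{\gamma,t}\le16$. Let $\pi(x)$ be the restriction of $x\in\Omega$ to the columns $i(\gamma)$.

Reserve one more free column $i_*$. If $\theta=\omega$, fix a set $B\subseteq\prod_p\lambda_p$ of cardinality $\kappa$. A \emph{node} of level $p$ is an element of $\prod_{q\le p}\lambda_q$, and $b|p$ is the node of level $p$ below $b\in B$. Assign to the nodes $s$ distinct coordinate functions $d_s$ from the cell $(i_*,1)$, with $d_s\in Y_p$ if $s$ has level $p$. Let $x_s$ be the point at which $d_s=1$ and all other coordinates vanish. Define vectors $w_b$ by
\[
w_b(p)=\sum_{q\le p}d_{b|q}\qquad(b\in B).
\]
If $\theta>\omega$, put $B=\emptyset$.

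A \emph{functional} is a finitely supported real function on $\theta\times\Omega$. We write it as $\varphi=\sum_jc_j\langle p_j,x_j\rangle$ and put $\varphi(z)=\sum_jc_j\,z(p_j)(x_j)$. Its \emph{mass} is its $\ell_1$-norm. For $a\in\pi(\Omega)$ let $\varphi^a$ be the part of $\varphi$ on which $\pi(x_j)=a$. If $\theta=\omega$, define the seminorm
\[
|\varphi|_B=\sum_a\,\sup_{b\in B}|\varphi^a(w_b)|,
\]
and call $\varphi$ \emph{$E$-small} if $|\varphi|_B\le2^{-\min E}$. If $\theta>\omega$, all functionals are $E$-small.

\begin{definition}\label{norming}
The sets $D(E)$, for intervals $E$, form the smallest family of absolutely convex sets of functionals with the following properties.
\begin{enumerate}[(D1)]
\item $\langle p,x\rangle\in D(E)$ for $p\in E$ and $x\in\Omega$.
\item $\frac14(\varphi_1+\dots+\varphi_n)\in D(E)$ whenever $n\le16$, $E_1<\dots<E_n$ are subintervals of $E$, $\varphi_k\in D(E_k)$, and
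\begin{enumerate}[(a)]
\item $\varphi_k$ is $E_k$-small for $1<k<n$;
\item if $I^\gamma_t$ meets at least two of $E_1,\dots,E_n$ and $\max E_k<\min\gamma$, then $d_{\gamma,t}(x)=1$ for all $(p,x)$ in the support of $\varphi_k$.
\end{enumerate}
\end{enumerate}
Let $D=\bigcup_ED(E)$ and $\|z\|=\sup_{\varphi\in D}|\varphi(z)|$.
\end{definition}

Suppose that we prescribe the contents of the columns $i(\gamma)$ for $\gamma$ in some set $\Gamma$ of schedules. A \emph{move} for this prescription is a map $(p,x)\mapsto(p,x')$ of $\theta\times\Omega$ into itself such that $x'$ has the prescribed contents on these columns and agrees with $x$ on all other free columns. Moves act linearly on functionals.

\begin{lemma}\label{closure}
Let $\varphi\in D(E)$.
\begin{enumerate}[(a)]
\item $\varphi$ is supported on the levels in $E$ and has mass at most $1$ on each of them. If $E\subseteq E'$, then $\varphi\in D(E')$.
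\item If $E'$ meets $E$, then the restriction of $\varphi$ to the levels in $E'$ is in $D(E\cap E')$.
\item Multiplying the coefficient of each $\langle p,x\rangle$ by $1-d_{\gamma,t}(x)$ keeps $\varphi$ in $D(E)$.
\item If $\min\gamma>\max E$ for all $\gamma\in\Gamma$, then every move for a prescription on $\Gamma$ keeps $\varphi$ in $D(E)$ and preserves $E$-smallness.
\end{enumerate}
\end{lemma}

\begin{proof}
All parts follow by induction on the construction of $\varphi$, and only the operation (D2) needs comment. In (b) use the nonempty sets $E_k\cap E'$. All of them except the first and the last equal $E_k$, so (D2)(a) persists. Only the last can have a smaller maximum than $E_k$, and (D2)(b) imposes nothing on the last one. In (c) each $\varphi^a$ is multiplied by a constant from $[0,1]$, so $|\cdot|_B$ does not increase. In (d) we have $w_b(p)(x')=w_b(p)(x)$, and $\pi(x')$ is a function of $\pi(x)$, so again $|\cdot|_B$ does not increase. The schedules which occur in (D2)(b) satisfy $\min\gamma\le\max E$, so their columns are not changed.
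\end{proof}

It follows that
\[
\sup_p\|z(p)\|\le\|z\|\le\sum_p\|z(p)\|,\qquad\|z\res[\beta,\alpha)\|\le\|z\|\quad(\beta<\alpha\le\theta).
\]
The vectors of finite norm form a Banach space. Let $W_0$ be the closure in it of the finitely supported vectors.

\subsection{Branch vectors}

\begin{lemma}\label{sharp}
Let $\theta=\omega$, $\varphi\in D(E)$ and $r>\max E$. There is a functional $\varphi^\sharp$ of mass at most $1$, supported on the level $r$, such that $\varphi-\varphi^\sharp$ is $E$-small.
\end{lemma}

\begin{proof}
For $\varphi=\langle p,x\rangle$ let $\varphi^\sharp=\langle r,x'\rangle$, where $x'$ comes from $x$ by setting to zero the coordinates $d_s$ for all nodes $s$ of level above $p$. Then $|\varphi-\varphi^\sharp|_B=0$. The conclusion passes to absolutely convex combinations. For $\varphi$ as in (D2) put $\varphi^\sharp=\frac14\sum_{k\in\{1,n\}}\varphi_k^\sharp$. Then $|\varphi-\varphi^\sharp|_B\le\frac14\sum_k2^{-\min E_k}\le2^{-\min E}$.
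\end{proof}

Let $w=\sum_bc_bw_b$ be a finite combination, and put $\hat w(s)=\sum_{b\supseteq s}c_b$. Since $\sum_sd_s\le1$, the norm $\|w(r)\|$ is the maximum of $|\hat w(s)|$ over the nodes of level at most $r$. Lemma \ref{sharp} therefore gives
\begin{equation}\label{tail}
\|w\res[p,\omega)\|\le\|\hat w\|_\infty+2^{-p}\sum_b|c_b|.
\end{equation}
In particular $\|w_b\|\le2$. Let $W$ be the closed linear span of $W_0$ and the vectors $w_b$, and let $\rho:W\to W/W_0$ be the quotient map. The density of $W$ is at most $\kappa$. If $\theta>\omega$, then $\rho=0$.

If $\theta=\omega$, put $\hat z(s)=\lim_pz(p)(x_s)$ for $z\in W$. Then
\begin{equation}\label{quot}
\|\rho z\|=\|\hat z\|_\infty=\lim_p\|z(p)\|.
\end{equation}
For the sum of a finitely supported vector and a finite combination $w$ this follows from \eqref{tail}, and the general case follows by approximation. Hence $W/W_0$ embeds isometrically into $C_0(L)$, where $L$ consists of the nodes, which are isolated, and of the points $b\in B$, whose basic neighbourhoods are the sets $\{b\}\cup\{b|q:q\ge p\}$. The space $L$ is locally compact and scattered. So every infinite dimensional closed subspace of $W/W_0$ contains a copy of $c_0$.

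\subsection{Lower estimates}

\begin{definition}
Let $c>0$. A sequence $(z_k)$ in $W$ is \emph{$c$-spread} if there are intervals $E_1<E_2<\cdots$ and $E_k$-small functionals $\varphi_k\in D(E_k)$ with $\varphi_k(z_k)>c$ for all $k$. It is \emph{spread} if it is $c$-spread for some $c>0$.
\end{definition}

\begin{lemma}\label{lower}
If $(z_k)$ is $c$-spread, then there is an infinite $N\subseteq\N$ with the following property. For all $16$-element subsets $K_1<K_2<\cdots$ of $N$ there are signs $\sigma_k$ such that the sequence $\big(\sum_{k\in K_t}\sigma_kz_k\big)_t$ is $4c$-spread.
\end{lemma}

\begin{proof}
Take $E_k$ and $\varphi_k$ as in the definition, and let $\delta=\sup_k\max E_k$. Apply Corollary \ref{subst}(b) to the function $z_k(p)$ and the point $x$, for each of the finitely many pairs $(p,x)$ in the support of $\varphi_k$. We get a finite set $\Gamma_k$ of schedules such that every prescription on a set disjoint from $\Gamma_k$ has a move which carries $\varphi_k$ to a functional $\varphi'_k$ with $\varphi'_k(z_k)>c$. Enlarge $E_k$ to the right, staying below $\delta$, so that each $\gamma\in\Gamma_k$ has $\min\gamma\le\max E_k$ or $\min\gamma\ge\delta$. Choose $N$ so that the enlarged intervals $E_k$, $k\in N$, are still successive.

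Let $K\subseteq N$ have $16$ elements. For a schedule $\gamma$, at most $15$ of the intervals $I^\gamma_t$ meet two or more of the $E_k$ with $k\in K$. So there is a content of the column $i(\gamma)$ which makes $d_{\gamma,t}=1$ for all these $t$. For $k\in K$, prescribe this content for every $\gamma$ with $\max E_k<\min\gamma<\delta$. None of these $\gamma$ is in $\Gamma_k$, so we obtain $\varphi'_k$ as above. By Lemma \ref{closure}(d), $\varphi'_k$ belongs to $D(E_k)$ and is $E_k$-small.

Let $E$ be the least interval containing the $E_k$ for $k\in K$. For every choice of signs, $\varphi_\sigma=\frac14\sum_{k\in K}\sigma_k\varphi'_k$ belongs to $D(E)$ by (D2), and it is $E$-small. The average of $\varphi_\sigma(\sum_{k\in K}\sigma_kz_k)$ over all signs equals $\frac14\sum_{k\in K}\varphi'_k(z_k)>4c$. So some choice of signs gives a value above $4c$. The intervals $E$ obtained for $K_1,K_2,\dots$ are successive.
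\end{proof}

Call a sequence $(z_k)$ in $W$ \emph{located} if for each $\eps>0$ there is a finite $F\subseteq\theta$ such that $\limsup_k\|z_k-z_k\res F\|\le\eps$.

\begin{lemma}\label{located}
If $\rho z_k\to0$ and $(z_k)$ has no spread subsequence, then $(z_k)$ is located.
\end{lemma}

\begin{proof}
We show by induction on $\alpha\le\theta$ that $(z_k\res\alpha)$ is located. Only limit $\alpha$ matter. It is enough to find, for each $\eps>0$, some $\beta<\alpha$ with $\limsup_k\|z_k\res[\beta,\alpha)\|\le\eps$. Suppose that there is none. By Lemma \ref{closure}(b), for each $\beta<\alpha$ there are arbitrarily large $k$ with $\varphi(z_k)>\eps$ for some $\varphi\in D([\beta,\beta'])$ and $\beta'<\alpha$. If $\theta>\omega$, this yields a spread subsequence. If $\theta=\omega$, we may take $k$ with $\|\rho z_k\|<\eps/2$, and then by \eqref{quot} a level $r>\beta'$ with $\|z_k(r)\|<\eps/2$. The functional $\frac12(\varphi-\varphi^\sharp)$ given by Lemma \ref{sharp} lies in $D([\beta,r])$, is $[\beta,r]$-small, and exceeds $\eps/4$ at $z_k$. So again we get a spread subsequence.
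\end{proof}

\begin{lemma}\label{wuC}
Every wuC sequence in $W$ is killed by $\rho$ and is located. The map $\rho$ is strictly singular.
\end{lemma}

\begin{proof}
A wuC sequence is never spread. Otherwise repeated use of Lemma \ref{lower} would give signed sums of its terms of arbitrarily large norm.

Let $(z_k)$ be wuC and suppose that $\rho$ does not kill it, so that $\theta=\omega$. After passing to a subsequence there are $c>0$ and nodes $s_k$ with $|\hat z_k(s_k)|>c$. The sums $\sum_j|\hat z_j(s)|$ are bounded uniformly in $s$. Passing to further subsequences, we may assume that the $s_k$ are distinct, that they form an antichain or an increasing chain (Ramsey), and that $\sum_{j\ne k}|\hat z_j(s_k)|<c/2$ for all $k$ (Rosenthal). Given $p<\omega$, let $K$ be any set of $2^p$ consecutive integers, and put
\[
\varphi=2^{-p}\sum_{k\in K}(-1)^k\langle r,x_{s_k}\rangle,\qquad z=\sum_{k\in K}(-1)^k\operatorname{sgn}(\hat z_k(s_k))\,z_k .
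\]
If $r>p$ is large enough, then $\varphi(z)>c/2$. For $b\in B$, the set of $k\in K$ with $s_k\subseteq b$ has at most one element or is an initial segment of $K$. Hence $|\varphi|_B\le2^{-p}$, and $\varphi$ is a $[p,r]$-small element of $D([p,r])$. Repeating this with successive intervals $[p,r]$ and successive sets $K$, we obtain a sequence which is both wuC and spread. This is impossible.

So $\rho z_k\to0$, and $(z_k)$ is located by Lemma \ref{located}. An infinite dimensional closed subspace on which $\rho$ is an isomorphism would contain a copy of $c_0$. Its basis would be a wuC sequence not killed by $\rho$.
\end{proof}

\subsection{Upper estimates}

Functions from $Y_0$ multiply vectors level by level.

\begin{lemma}\label{tie}
Let $u$ and $u'$ be finitely supported, with $u$ supported below $\min\gamma$ and $u'$ supported in $I^\gamma_t$. Then
\[
\|(1-d_{\gamma,t})u+u'\|\le\tfrac54\max(\|u\|,\|u'\|).
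\]
\end{lemma}

\begin{proof}
Put $v=(1-d_{\gamma,t})u$. By Lemma \ref{closure}(c), $\|v\|\le\|u\|$. It is enough to test $v+u'$ on the functionals from (D1) and (D2), and the first case is trivial. Let $\varphi=\frac14\sum_k\varphi_k$ be as in (D2). If $I^\gamma_t$ meets at most one $E_k$, then $|\varphi(u')|\le\frac14\|u'\|$ and $|\varphi(v)|\le\|u\|$. Otherwise (D2)(b) gives $\varphi_k(v)=0$ whenever $\max E_k<\min\gamma$. At most one other $E_k$ meets the support of $v$. So $|\varphi(v)|\le\frac14\|u\|$, while $|\varphi(u')|\le\|u'\|$.
\end{proof}

\begin{proposition}\label{conflict}
Let $V\supseteq W$ be a Banach space, and let $S:W\to V$ be an operator whose restriction to each $Y_p$ is weakly compact. Suppose that $(u_k)$ is a bounded block sequence, $z_k\in W$ and $\|Su_k-z_k\|\to0$. Then $(z_k)$ is weakly null and has no spread subsequence.
\end{proposition}

\begin{proof}
Let $\|u_k\|\le a$ for all $k$. We claim that for each $j\ge0$ there are sets $K_1<K_2<\cdots$ of size $2^j$, intervals $I_1<I_2<\cdots$ and, for all $\sigma\in\{-1,1\}^{K_t}$, finitely supported vectors $u_{t,\sigma}$ with supports in $I_t$, such that
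\begin{equation}\label{upper}
\|u_{t,\sigma}\|\le(5/4)^ja,\qquad\lim_{t\to\infty}\max_\sigma\Big\|Su_{t,\sigma}-\sum_{k\in K_t}\sigma_kz_k\Big\|=0.
\end{equation}
This is clear for $j=0$. Assume it for $j$, fix $s$, and consider the schedule $\gamma=(I_{s+t})_{t\in\N}$. For each $\sigma$, the sequence $(d_{\gamma,t}u_{s,\sigma})_t$ is supported on a fixed finite set of levels and is wuC on each of them. So $S$ kills it. Choose $t$ with $\|S(d_{\gamma,t}u_{s,\sigma})\|<1/s$ for all $\sigma$. To the set $K_s\cup K_{s+t}$ assign the vectors
\[
(1-d_{\gamma,t})u_{s,\sigma}+u_{s+t,\sigma'} .
\]
Their norms are at most $(5/4)^{j+1}a$ by Lemma \ref{tie}. Now repeat this with a new $s$ larger than $s+t$, and so on. This proves the claim, which applies equally to every subsequence.

If a functional $z^*\in W^*$ of norm one exceeded $c>0$ on a subsequence of $(z_k)$, then \eqref{upper} would give $2^jc\le(5/4)^ja\|S\|$ for all $j$. So $(z_k)$ is weakly null.

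Suppose that a subsequence is $c$-spread. Pass to the set $N$ from Lemma \ref{lower}, apply the claim with $j=4$, and take the signs which that lemma provides. Since $(5/4)^4<3$, we get new sequences satisfying the hypotheses of the proposition, of which the first is bounded by $3a$ and the second is $4c$-spread. After $n$ repetitions we get $4^nc\le3^na\|S\|$, which is false for large $n$.
\end{proof}

\section{The construction for the remaining densities}

Every level is complemented in $W$. We now pass to a subspace in which the levels are linked.

Reserve free columns $i(p,j)$ for $0<p<\theta$ and $j\in\N$, and put $t_{p,j}=d_{i(p,j),1,0}$. Let $m$ be the probability measure under which the $t_{p,j}$ are independent and uniform on $[0,1]$, and all other coordinates vanish. Let $G_{p,j}$ be a function of $t_{p,j}$ with the standard Gaussian distribution. Let $r_j$ be a function of $t_{1,j}$ which takes the values $\pm1$ with equal probability. Define operators from $Y_0$ and from $Y_p$, $p>0$, into Hilbert spaces by
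\[
Q_0v=\Big(\int vG_{p,j}\,dm\Big)_{0<p<\theta,\ j\in\N},\qquad Q_pv=\Big(\int vr_j\,dm\Big)_{j\in\N}.
\]
Each $Y_p$ contains all continuous functions of the variables $t_{q,j}$. On the spans of the Gaussians and of the $r_j$, the $L_1$-norm and the $L_2$-norm are equivalent. So the adjoints $Q_p^*$ are bounded below, and every $Q_p$ is onto. Put $N_p=\ker Q_p$. There is a constant $C$ such that each $h$ in the range of $Q_p$ has a preimage of norm at most $C\|h\|$. By Bessel's inequality,
\begin{equation}\label{near}
\dist(v,N_p)\le C\|Q_pv\|\le C\|v\|_{L_2(m)}\qquad(v\in Y_p).
\end{equation}
A wuC sequence in $Y_p$ tends to $0$ in $L_2(m)$. So it has a subsequence which differs by an absolutely summable sequence from a wuC sequence in $N_p$. In particular:
\begin{equation}\label{pass}
\text{an operator on $Y_p$ which kills wuC sequences from $N_p$ is weakly compact.}
\end{equation}

\begin{definition}
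Let $X$ be the closed subspace of $W$ consisting of all $z$ such that
\[
\int z(0)G_{p,j}\,dm=\int z(p)r_j\,dm\qquad(0<p<\theta,\ j\in\N).
\]
\end{definition}

The space $X$ contains each $N_p$, and so contains the $1$-separated functions $d_{i_*,1,\xi}$, $\xi<\lambda_p$, on the level $p$. It also contains the $1$-separated vectors $w_b$. Hence its density is $\kappa$. By adding a suitable vector on the level $0$ we see that
\begin{equation}\label{cut}
\dist(z\res[\beta,\alpha),X)\le C\|Q_0z(0)\|\qquad(z\in X,\ 0<\beta<\alpha\le\theta).
\end{equation}

\begin{lemma}\label{entries}
Let $q\le p$ and let $T:N_p\to Y_q$ be an operator. There is $g\in Y_p$ such that $Tv_k-gv_k\to0$ for all wuC sequences $(v_k)$ in $N_p$. If $q<p$, then $g=0$.
\end{lemma}

\begin{proof}
Extend $T$ to an operator from $Y_p$ to $\ell_\infty(\Omega_{\lambda_p})$. By \eqref{near} the extension is tame, as witnessed by a multiple of $m$. So Proposition \ref{few} gives $g$. Let $q<p$. Take a column $i\in\lambda_p\setminus\lambda_q$ on which $g$ does not depend, and put $v_k=d_{i,1,k}\in N_p$. The function $Tv_k$ does not depend on the column $i$, while $gv_k$ vanishes wherever this column is zero. So $\|Tv_k\|\le\|Tv_k-gv_k\|\to0$. Hence $\|gv_k\|\to0$, and $g=0$ by \eqref{test}.
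\end{proof}

This gives no information on operators from a lower level to a higher one. For projections none is needed.

\begin{proposition}\label{dichotomy}
If $P$ is a projection on $X$, then $P$ or $I-P$ kills all wuC sequences in $X$.
\end{proposition}

\begin{proof}
By Lemma \ref{entries} there are $g_p\in Y_p$ such that, for each wuC sequence $(v_k)$ in $N_p$,
\begin{equation}\label{triangle}
(Pv_k)(p)-g_pv_k\to0,\qquad(Pv_k)(q)\to0\quad(q<p).
\end{equation}

\emph{Step 1.} We show that if $(z_k)$ is wuC in $X$ and $z_k(p)\to0$ for all $p<q$, then
\begin{equation}\label{diag}
(Pz_k)(q)-g_qz_k(q)\to0.
\end{equation}
Fix $\eps>0$ and an arbitrary subsequence. By Lemma \ref{wuC} there is a finite $F$ with $\limsup_k\|z_k-z_k\res F\|\le\eps$. If $q\notin F$, we add it to $F$, which at most doubles the bound. Along a further subsequence there are wuC sequences $(v_{k,p})_k$ in $N_p$ with $v_{k,p}-z_k(p)\to0$, for $p\in F$. Those with $p<q$ tend to $0$, and \eqref{triangle} applies to the others. So along this subsequence the upper limit of the norms in \eqref{diag} is at most $2\eps\|P\|$. This proves \eqref{diag}.

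Let $(v_k)$ be wuC in $N_q$. Apply \eqref{diag} to $z_k=Pv_k$ and use $P^2=P$ and \eqref{triangle}. We get $(g_q-g_q^2)v_k\to0$. By \eqref{test} and Lemma \ref{connected}, each $g_q$ is the constant $0$ or $1$.

\emph{Step 2.} We show that $g_p=g_0$ for all $p>0$. Let $X_p=X\cap(Y_0\oplus Y_p)$. Regard $z\mapsto(Pz)(0)$ and $z\mapsto(Pz)(p)$ as operators from $X_p$ to $L_\infty(m)$, and extend them to $Y_0\oplus Y_p$. By \eqref{triangle} and \eqref{pass}, the extensions have the form
\[
(u,v)\mapsto g_0u+S_0(u,v),\qquad(u,v)\mapsto Uu+g_pv+S_pv,
\]
where $U$ is some operator and $S_0,S_p$ are weakly compact. Define $G,R:L_\infty(m)\to\ell_2$ by $Gf=(\int fG_{p,j}\,dm)_j$ and $Rf=(\int fr_j\,dm)_j$. They are weakly compact and so kill weakly null sequences. Thus $GS_0$ and $RS_p$ are compact. If $(u,v)\in X_p$, then both $(u,v)$ and its image under $P$ satisfy the equations defining $X$. Therefore
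\[
(g_0-g_p)Gu-RUu=RS_pv-GS_0(u,v).
\]

Let $H\subseteq Y_0$ be the space of continuous functions of the variables $t_{p,j}$, $j\in\N$. By independence, for each $u\in H$ there is $v$ with $(u,v)\in X_p$ and $\|v\|\le C\|u\|$. Hence $(g_0-g_p)G-RU$ is compact on $H$. This implies that
\[
\eps_j=\sup_{u\in H,\ \|u\|\le1}\Big|(g_0-g_p)\int uG_{p,j}\,dm-\int r_j\,Uu\,dm\Big|\longrightarrow0.
\]
Let $M_n$ be the expected maximum of $n$ independent standard Gaussians, so that $M_n\to\infty$. Choose a set $J$ of $n$ indices $j$ with $\eps_j<1/n$. Approximating the sets on which $G_{p,j}$ is the largest of these $n$ Gaussians, we find nonnegative $u_j\in H$ with $\sum_{j\in J}u_j\le1$ and $\sum_{j\in J}\int u_jG_{p,j}\,dm\ge M_n-1$. All sums $\sum\pm u_j$ have norm at most $1$, so $\sum_j|Uu_j|\le\|U\|$ almost everywhere. Since $|r_j|=1$, we obtain $|g_0-g_p|(M_n-1)\le\|U\|+1$ for all $n$. Thus $g_p=g_0$.

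\emph{Step 3.} Replacing $P$ by $I-P$ if necessary, assume that all $g_p$ are $0$. Let $(y_k)$ be wuC in $X$ and put $z_k=Py_k$. As $Pz_k=z_k$, induction on $q$ using \eqref{diag} shows that $z_k(q)\to0$ for every level $q$. The sequence $(z_k)$ is located by Lemma \ref{wuC}, so $z_k\to0$.
\end{proof}

\begin{proposition}\label{finite}
A projection $P$ on $X$ which kills all wuC sequences has finite rank.
\end{proposition}

\begin{proof}
Embed $W$ isometrically in some $V=\ell_\infty(\Gamma)$ and extend $P$ to an operator $S:W\to V$. By \eqref{pass}, the restriction of $S$ to each $Y_p$ is weakly compact. So it is strictly singular and kills weakly null sequences.

Suppose that $Z=P(X)$ is infinite dimensional. For $\alpha\le\theta$ define $S_\alpha:Z\to V$ by $S_\alpha z=S(z\res\alpha)$. Since $S_\theta$ is the inclusion, there is a least $\alpha$ for which $S_\alpha$ is not strictly singular. Sums of strictly singular operators are strictly singular, so $\alpha$ is a limit ordinal. Choose $c>0$ and an infinite dimensional subspace $Z'\subseteq Z$ on which $\|S_\alpha z\|\ge c\|z\|$.

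The operators $S_\beta$ for $\beta<\alpha$, the map $\rho$ (Lemma \ref{wuC}) and the map $z\mapsto Q_0z(0)$ are strictly singular. So we can recursively choose levels $0<\beta_1<\beta_2<\dots<\alpha$, unit vectors $v_k\in Z'$, and finitely supported $u_k$ with supports in $[\beta_k,\beta_{k+1})$, such that
\[
\|S_{\beta_k}v_k\|+\|\rho v_k\|+\|Q_0v_k(0)\|<1/k,\qquad\|u_k-v_k\res[\beta_k,\alpha)\|<1/k.
\]
To get $u_k$, take a finitely supported vector within $1/k$ of $v_k$ and restrict it to $[\beta_k,\alpha)$. Then $(u_k)$ is a bounded block sequence and $\|Su_k-S_\alpha v_k\|\to0$. In particular $\liminf_k\|Su_k\|\ge c$.

There are $z_k\in Z$ with $\|Su_k-z_k\|\to0$ and $\rho z_k\to0$. Indeed, if $\theta=\omega$, then $\alpha=\theta$ and we take $z_k=v_k$. If $\theta>\omega$, then $\rho=0$. In this case \eqref{cut} gives $u'_k\in X$ with $\|u_k-u'_k\|\to0$, and we take $z_k=Pu'_k$.

By Proposition \ref{conflict} and Lemma \ref{located}, $(z_k)$ is weakly null and located. Given $\eps>0$, choose a finite $F$ with $\limsup_k\|z_k-z_k\res F\|\le\eps$. Each sequence $(z_k(p))_k$ is weakly null, so $S(z_k\res F)\to0$. Since $z_k=Sz_k$, we get $\limsup_k\|z_k\|\le\eps\|S\|$. Thus $z_k\to0$, which contradicts $\liminf_k\|Su_k\|\ge c$.
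\end{proof}

\begin{theorem}\label{singular}
Let $\lambda>\cc$ be singular, with $\mu^\omega<\lambda$ for all $\mu<\lambda$. If $\lambda\le\kappa\le\lambda^\omega$, then there is an indecomposable Banach space of density $\kappa$.
\end{theorem}

\begin{proof}
The space $X$ has density $\kappa$, and it is indecomposable by Propositions \ref{dichotomy} and \ref{finite}.
\end{proof}

\end{document}
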